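\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\mass}{\mathrm{mass}}
\newcommand{\cI}{\mathcal{I}}

\title{On the singular set of the J-equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine where, and by how much, the J-equation fails to be solvable for an arbitrary pair of K\"ahler classes. The singular set of the solution at the minimal slope is an analytic subset, and it is described exactly by intersection numbers. Intersection numbers also compute the infimum of every convex energy of $\tr_\omega\chi$, and the J-flow attains all these infima in the limit. The method also proves the conjecture of Collins and Tosatti on restricted volumes of big classes.
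\end{abstract}

\section{Introduction}

Our goal is a numerical criterion for the J-equation which holds point by point and assumes no stability. Let $M$ be a compact connected manifold of dimension $n\ge2$ with K\"ahler forms $\omega_0$ and $\chi$. Write $dd^c=\sqrt{-1}\partial\bar\partial$ and $\omega_u=\omega_0+dd^cu$. The J-equation and the J-flow are
\[\tr_{\omega_\varphi}\chi=c_0:=\frac{n[\chi]\cdot[\omega_0]^{n-1}}{[\omega_0]^n},\qquad \frac{\partial\varphi}{\partial t}=-\tr_{\omega_\varphi}\chi.\]
We omit the usual additive constant in the flow.

The equation goes back to Donaldson \cite{Donaldson} and X.~X.~Chen \cite{XChen1,XChen2}. Song-Weinkove \cite{SongWeinkove} showed that it is solvable exactly when there is a smooth subsolution, and Lejmi-Sz\'ekelyhidi \cite{LejmiSzekelyhidi} conjectured a numerical criterion. G.~Chen \cite[Theorem 1.1]{Chen} proved that solvability is equivalent to a uniform version of their inequalities. The uniformity was removed by Datar-Pingali \cite{DatarPingali} for projective manifolds and by Song \cite{Song} in general. In the semistable case, Murakami \cite{Murakami} constructed a weak solution, and Fang-Ma \cite{FangMa} proved that its singular set is the union of the subvarieties on which equality holds.

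For unstable classes, Datar-Mete-Song \cite{DatarMeteSong} proposed to replace $c_0$ by a smaller constant. We normalize currents of integration by $dd^c\log|h|^2=[h=0]$.

\begin{definition}
A \emph{model} consists of a composition $\pi:Y\to M$ of blow-ups with smooth centers and an effective real divisor $D$ such that $L=\pi^*[\omega_0]-[D]$ is a K\"ahler class. The slope of an irreducible subvariety $W\subseteq Y$ of dimension $q\ge1$ is
\[\mu_W(L)=\frac{q\,\pi^*[\chi]\cdot L^{q-1}\cdot W}{L^q\cdot W}.\]
The \emph{minimal slope} $\zeta$ is the infimum of $\mu_Y(L)$ over all models. The \emph{level} of a model is $\sup_W\mu_W(L)$, where $W=Y$ is allowed.

Let $V\subsetneq M$ be irreducible of positive dimension. A model is \emph{adapted} to $V$ if $V$ is not contained in the image of the union of $D$ and the exceptional locus. Writing $V'$ for the strict transform, the \emph{restricted slope} of $V$ is
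\[\zeta_V=\lim_{s\downarrow\zeta}\ \inf\{\mu_{V'}(L):L\text{ is adapted to }V\text{ and has level}\le s\},\]
with $\inf\emptyset=+\infty$.
\end{definition}

These numbers depend only on $[\omega_0]$ and $[\chi]$. Datar-Mete-Song define $\zeta$ with nef and big classes $L$, which gives the same number. The strongest earlier result for arbitrary classes is the following theorem of Liu, which confirms their conjecture.

\begin{theorem}[{\cite[Theorems 1.1 and 1.2]{Liu}}]\label{Liu}
There is a unique K\"ahler current $T\in[\omega_0]$ whose non-pluripolar products satisfy $n\chi\wedge\langle T^{n-1}\rangle=\zeta\langle T^n\rangle$. Outside some proper analytic subset, $T$ is smooth and $\tr_T\chi=\zeta$. From any initial metric, the J-flow converges to $T$ as currents, and locally smoothly outside this subset.
\end{theorem}

The subset in Theorem \ref{Liu} is the pole set of an auxiliary function, and it is only known to contain the singular set of $T$. We identify the singular set itself.

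For a positive $(1,1)$-form $A$, let $\sigma_1\ge\sigma_2\ge\cdots$ be the eigenvalues of $\chi$ with respect to $A$, followed by zeros. Put
\[P_k(A)=\sigma_1+\cdots+\sigma_k,\qquad P=P_{n-1},\qquad Q(A)=\tr_A\chi,\]
with value $+\infty$ if $A$ is degenerate. A subscript indicates a reference form other than $\chi$. For a closed positive current $S$, the inequality $P_k(S)\le f$ means that the absolutely continuous part satisfies $P_k(S_\ac)\le f$ almost everywhere.

For a coherent ideal $\mathfrak a$, let $|\mathfrak a|$ be the norm of local generators, patched by a partition of unity as in \cite[Lemma 2.1]{DemaillyPaun}. It is Lipschitz, and $\log|\mathfrak a|$ is quasi-psh. An $\omega_0$-psh function $v$ has \emph{analytic singularities} if $v=a\log|\mathfrak a|+O(1)$ for some $\mathfrak a$ and $a>0$, and if on every principalization $\pi$ of $\mathfrak a$ we have $\pi^*\omega_v=\theta+[D]$ with $\theta$ smooth. A \emph{strict subsolution} is such a function $\psi$ with $P(\omega_\psi)\le\zeta-\epsilon$ for some $\epsilon>0$.

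\begin{theorem}[Main Theorem]\label{Main}
For any $(M,\omega_0,\chi)$ and any $x\in M$, the following are equivalent:

(1) $T$ is smooth near $x$;

(2) $T\le C\chi$ near $x$ for some constant $C$;

(3) from every initial metric, the J-flow converges smoothly near $x$;

(4) some strict subsolution has no pole at $x$;

(5) $\zeta_V<\zeta$ for every irreducible $V\subsetneq M$ of positive dimension containing $x$.

\noindent The points where these conditions fail form a proper analytic subset without isolated points. This subset depends only on $[\omega_0]$ and $[\chi]$.
\end{theorem}

\begin{remark}
Suppose that $\mu_V([\omega_0])<c_0$ for all proper $V$. Then $\zeta=c_0$ by \cite{Fu}, and the trivial model gives (5) at every point. So Theorem \ref{Main} contains the existence theorems of \cite{Chen,DatarPingali,Song}. In the semistable case its singular set is the one found in \cite{FangMa}. The unstable case is the new one.
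\end{remark}

The second result measures the failure of the equation. Define the convex function
\[F(s)=\max\Big\{0,\ \sup_{\text{models}}\big(sL^n-n\pi^*[\chi]\cdot L^{n-1}\big)\Big\},\]
and let $\nu=F''$ in the sense of distributions.

\begin{theorem}\label{Energy}
The measure $\nu$ has compact support, mass $[\omega_0]^n$ and barycenter $c_0$. The minimum of its support is $\zeta$. For every solution $\omega_t$ of the J-flow, the push-forward of $\omega_t^n$ by $\tr_{\omega_t}\chi$ converges weakly to $\nu$. For every convex $\Phi:\mathbb R\to\mathbb R$,
\[\inf_{\omega}\int_M\Phi(\tr_\omega\chi)\,\omega^n=\lim_{t\to\infty}\int_M\Phi(\tr_{\omega_t}\chi)\,\omega_t^n=\int\Phi\,d\nu,\]
where $\omega$ ranges over the K\"ahler forms in $[\omega_0]$.
\end{theorem}

\begin{remark}
For example, $\inf_\omega\int_M|\tr_\omega\chi-c_0|\,\omega^n=2F(c_0)$. The choice $\Phi(s)=(s-c_0)^2$ gives the moment map energy, for which \cite{LejmiSzekelyhidi} proved a lower bound. Together with Theorem \ref{Liu}, it shows that $T$ is the limit of an energy minimizing sequence. This was conjectured in \cite{DatarMeteSong} and proved there for certain projective bundles.
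\end{remark}

Theorem \ref{Main} has a counterpart for a big class $\alpha$. For $V$ irreducible of dimension $p\ge1$, Collins-Tosatti \cite{CollinsTosatti2} define
\[\mathrm{vol}_{M|V}(\alpha)=\lim_{\delta\downarrow0}\ \sup_S\int_V(S+\delta\chi)^p.\]
Here $S\in\alpha$ satisfies $S\ge-\delta\chi$ and has analytic singularities which do not contain $V$. The integral is over the regular points of $V$ at which $S$ is smooth, and $\sup\emptyset=0$. They conjectured the following statement.

\begin{theorem}\label{Restricted}
The non-K\"ahler locus of a big class $\alpha$ on a compact K\"ahler manifold is the union of the subvarieties $V$ with $\mathrm{vol}_{M|V}(\alpha)=0$.
\end{theorem}

\begin{remark}
This was known for divisor classes on projective manifolds \cite{ELMNP} and for nef classes \cite{CollinsTosatti1}. The divisorial components were treated by Witt Nystr\"om and Vu \cite{WittNystrom,Vu}; see also \cite{Tosatti2}. We have not found the general case in the literature.
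\end{remark}

The proof of Theorem \ref{Main} has three steps. We write $\cI(u)$ for the ideal of germs $h$ such that $|h|^2e^{-u}$ is locally integrable.

\medskip
Step 1: Regularize with a loss of order $1/m$.

\begin{theorem}\label{Regularization}
Let $u$ be $\omega_0$-psh with $P_k(\omega_u)\le f$, where $f>0$ is smooth. For all integers $m\ge C$ there is an $\omega_0$-psh function $u_m\le0$ with analytic singularities such that
\[u_m=\tfrac2m\log|\cI(mu)|+O(1),\qquad u\le u_m+O(1),\qquad P_k(\omega_{u_m})\le f+\tfrac Cm.\]
The constant $C$ depends only on $(M,\omega_0,\chi)$ and $\|f\|_{C^2}$. The function $u_m$ does not depend on $k$ or $f$.
\end{theorem}

Liu \cite{Liu} showed that Demailly's Bergman approximation preserves such inequalities up to a small error. Fang-Ma \cite{FangMa} obtained a linear error for a different regularization. We need the ideal and the rate together, so Section 2 contains a proof.

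\medskip
Step 2: Obtain regularity from a strict subsolution.

\begin{theorem}\label{Analysis}
Strict subsolutions exist. The J-flow converges to $T$ locally smoothly outside the poles of any one of them.
\end{theorem}

Liu's proof of Theorem \ref{Liu} constructs one strict subsolution and proves this convergence for it. Section 3 gives a short proof of the form we need.

\medskip
Step 3: Remove a component of the pole set. An $\omega_0$-psh function on a subvariety $V$ will mean one on a resolution of $V$, not identically $-\infty$. We suppress pull-backs of functions.

\begin{theorem}\label{Removal}
Fix $k$ and $s>0$. Let $\psi$ have analytic singularities with $P_k(\omega_\psi)\le s-\epsilon_0$, where $\epsilon_0>0$. Let $V$ be an irreducible component of its pole set. If $\dim V>0$, assume that there is $\epsilon>0$ with the following property.
\begin{itemize}
\item[(H)] For every $\delta>0$ there are $\omega_0$-psh functions $v$ on $M$ and $w$ on $V$ such that $P_k(\omega_v)\le s+\delta$ on $M$, and $w\le v$ and $P_k(\omega_w)\le s-\epsilon$ on $V$.
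\end{itemize}
Then there is $\psi'$ with analytic singularities, whose poles do not contain $V$, such that $P_k(\omega_{\psi'})\le s-\epsilon'$ for some $\epsilon'>0$.
\end{theorem}

This is the main new ingredient, and we outline it here. In \cite{Chen,Song,CollinsTosatti1} the functions $v$ can be taken smooth. In our case they have poles, which may become more and more tangent to $V$ as $\delta\to0$. So we can only extend $w$ to a thin cusp-shaped neighborhood of $V$ which avoids them. By Step 1, only the multiple $O(1/m)$ of $\psi$ is needed to restore strictness, and this keeps the cost of the cusp bounded by a fixed multiple of a difference $u_m-u_{m_0}$. The masses of $u_m$ and $u_{m_0}$ on $V$ can be made close, and then a lemma of Darvas-Di Nezza-Lu lets $w$ absorb this cost.

Theorems \ref{Removal} and \ref{Main} are proved in Section 4. Sections 5 and 6 prove Theorems \ref{Energy} and \ref{Restricted}.

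\section{Regularization}

For $b\ge0$, put $Q_b(A)=Q(A)+b\chi^n/A^n$. The functions $P_k$ and $Q_b$ are convex and decreasing in $A$, and increasing in $\chi$. The trace of $\chi$ with respect to $A$ on a subspace of dimension at most $k$ is at most $P_k(A)$. If $P_k(A)\le s$, then $A\ge\chi/s$, and hence
\begin{equation}\label{Perturb}
P_k(A-\delta\chi)\le\frac{P_k(A)}{1-\delta s}\qquad(0\le\delta<1/s).
\end{equation}

\begin{lemma}\label{Closure}
Let $R$ be $P_k$ or $Q_b$.

(1) If $S_j\to S$ weakly, $R(S_j)\le f_j$ and $f_j\to f$ in $L^1$, then $R(S)\le f$.

(2) For a constant $s$, the condition $R(dd^c\phi)\le s$ on psh functions is preserved by maxima, and by regularized suprema of families which are locally bounded above.
\end{lemma}
\begin{proof}
On a coordinate ball take a constant form $0<\chi_0\le\chi$ and a smoothing kernel $\rho_r$. By Jensen's inequality, $R_{\chi_0}(S_j*\rho_r)\le f_j*\rho_r$. Let $j\to\infty$, and then let $r\to0$ using $S*\rho_r\to S_\ac$ almost everywhere. Shrinking the balls gives (1).

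For (2), smooth two functions in the same way. The Hessian of their regularized maximum dominates a convex combination of their Hessians, so (1) gives the claim for maxima. Suprema follow from Choquet's lemma and (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Regularization}]
Fix finitely many coordinate balls $B_i'\Subset B_i$ such that the $B_i'$ cover $M$, and potentials $\rho_i$ of $\omega_0$ near $\overline{B_i}$. On one ball $B$ put $\phi=u+\rho$ and $H=(dd^c\phi)_\ac\ge\chi/\sup f$. Let $\mathcal H$ be the space of holomorphic functions in $L^2(B,e^{-m\phi})$, with Bergman kernel $K$ on the diagonal. Put $H_m=\frac1m dd^c\log K$.

Fix $x\in B'$ with $K(x)>0$. Let $e\in\mathcal H$ be a unit vector with $|e(x)|^2=K(x)$; it is orthogonal to the functions vanishing at $x$. Let $\mu_x$ be the probability measure with density $|e|^2e^{-m\phi}$. We claim that for every polynomial $\ell$ with $\ell(x)=0$,
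\begin{equation}\label{Bergman}
\int\ell\,d\mu_x=0,\qquad |d\ell|^2_{H_m}(x)\le m\int|\ell|^2d\mu_x\le\int|d\ell|^2_H\,d\mu_x.
\end{equation}
The equality holds because $\ell e\perp e$. For a tangent vector $X$, the Bergman form $mH_m(X,\bar X)$ is the supremum of $|dg(X)|^2/K(x)$ over unit vectors $g\in\mathcal H$ vanishing at $x$. Taking $g$ proportional to $\ell e$ gives the first inequality.

For the second, note that $\bar\ell e\perp\mathcal H$, since $h\ell\perp e$ for all $h\in\mathcal H$. So $\bar\ell e$ is the minimal solution of $\bar\partial g=e\,d\bar\ell$, and H\"ormander's estimate gives the bound. To justify it for the singular weight, apply it to the convolutions $\phi*\rho_r\downarrow\phi$. Their Hessians are uniformly positive and tend to $H$ almost everywhere, so dominated convergence applies.

Taking $\ell=z_j-x_j$ gives $\int|z-x|^2d\mu_x\le C/m$. Since $\chi$ is K\"ahler, there are quadratic polynomials $\ell_1,\dots,\ell_n$ vanishing at $x$ such that
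\[\sum\sqrt{-1}\,d\ell_j\wedge d\bar\ell_j\le(1+C|z-x|^2)\chi\quad\text{on }B,\]
with equality at $x$. After a unitary change, $P_k(H_m)(x)=\sum_{j\le k}|d\ell_j|^2_{H_m}(x)$. On $B$ we have $\sum_{j\le k}|d\ell_j|_H^2\le(1+C|z-x|^2)P_k(H)$. Therefore
\[P_k(H_m)(x)\le\int(1+C|z-x|^2)f\,d\mu_x\le f(x)+\frac Cm,\]
because the linear term in the Taylor expansion of $f$ has integral zero.

We glue as in \cite{Demailly}. On $B_i'\cap B_j'$,
\begin{equation}\label{Overlap}
K_ie^{-m\rho_i}\le CK_je^{-m\rho_j}
\end{equation}
with $C$ independent of $m$ and $u$. Indeed, on a ball of fixed radius around $x$ write $\rho_i-\rho_j=2\,\mathrm{Re}\,h$ with $h$ holomorphic. Take $e$ as above for $B_i$ and cut off $e\cdot e^{-mh}$. Correct it by solving $\bar\partial$ on $B_j$ with the weight $m(u+\rho_j)+2n\log|z-x|+|z|^2$. The result is holomorphic, has the same value at $x$, and has norm at most $C$. This proves \eqref{Overlap}.

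Choose smooth functions $-1\le\tau_i\le0$ which equal $-1$ near $\partial B_i'$ and vanish on smaller balls that still cover $M$. For a large fixed $C'$, let $u_m$ be the regularized maximum, with parameter $1/m$, of the functions
\[\tfrac1m(\log K_i+C'\tau_i)-\rho_i\quad\text{on }B_i',\]
minus a constant. By \eqref{Overlap} this is smooth outside the poles. The cut-offs cost $C\chi/m$ in the Hessian, so \eqref{Perturb} and convexity give the bound for $P_k$.

The Ohsawa-Takegoshi theorem gives $u\le u_m+O(1)$. The space $\mathcal H$ generates $\cI(mu)$. So on a principalization, $K_i$ is the squared modulus of a local generator times a smooth positive function. The regularized maximum commutes with adding a common function, so $u_m$ has analytic singularities of the stated type.
\end{proof}

\begin{lemma}\label{Models}
Let $v$ have analytic singularities and $Q(\omega_v)\le s$. Write $\pi^*\omega_v=\theta+[D]$ on a principalization $Y$ which is an isomorphism outside the poles. Then $[\theta]$ is a limit of models on $Y$ of level at most $s+o(1)$, adapted to every $V$ not contained in the poles.

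In particular, if a closed positive current $S\in[\omega_0]$ has $Q(S)\le s$, then $\zeta\le s$.
\end{lemma}
\begin{proof}
There is a K\"ahler form $\kappa\in\pi^*[\omega_0]-[E]$ with $E$ effective and exceptional. The K\"ahler form $(1-t)\theta+t\kappa$ has $Q_{\pi^*\chi}\le s/(1-t)$, and this bounds all slopes of its class. Let $t\downarrow0$. The last statement follows from Theorem \ref{Regularization}.
\end{proof}

\section{The analysis part}

We use the following result of G.~Chen.

\begin{theorem}[{\cite[Theorems 1.11 and 1.14]{Chen}}]\label{Chen}
Let $\theta$ and $\chi$ be K\"ahler forms on a compact manifold $Y^n$. Let $s>0$, and let $f>-\frac1{2n}s^{1-n}$ be smooth with
\[\int f\chi^n=\int(s\theta^n-n\chi\wedge\theta^{n-1})\ge0.\]
Suppose that $P(\theta)<s$, or that the supremum of the slopes of all subvarieties $W\subseteq Y$ is less than $s$. Then some K\"ahler form $\omega\in[\theta]$ satisfies $Q(\omega)+f\chi^n/\omega^n=s$ and $P(\omega)<s$.
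\end{theorem}

The next lemma holds in any dimension and needs no stability.

\begin{lemma}\label{Flow}
Let $\theta$ and $\chi$ be K\"ahler forms on a compact connected manifold, and let $b\ge0$. The flow $\dot\varphi=-Q_b(\theta+dd^c\varphi)$, $\varphi_0=0$, exists for all time. Along it, $\min Q_b$ increases to a finite limit $\xi$. There is a closed positive current $S\in[\theta]$ with $Q_b(S)\le\xi$.
\end{lemma}
\begin{proof}
Write $\omega=\theta+dd^c\varphi$. In normal coordinates for $\chi$ with $g_{i\bar j}=\lambda_i\delta_{ij}$, the linearized operator is $\tilde\Delta=\sum a_i\partial_i\partial_{\bar i}$, where $a_i=\lambda_i^{-2}+b\lambda_i^{-1}/\prod_j\lambda_j$. Since $(\partial_t-\tilde\Delta)Q_b=0$, the minimum of $Q_b$ increases and its maximum decreases. In particular $\omega\ge\chi/C$.

Differentiating twice as in \cite[Lemma 3.1]{SongWeinkove} and \cite[Proposition 2.1]{Chen},
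\[(\partial_t-\tilde\Delta)\tr_\chi\omega\le C\,\tr_\chi\omega-\sum_{i,j,l}a_i\lambda_j^{-1}|g_{i\bar j,l}|^2.\]
The Cauchy-Schwarz inequality gives $|\partial_i\tr_\chi\omega|^2\le\tr_\chi\omega\sum_j\lambda_j^{-1}|g_{i\bar j,j}|^2$. Hence
\begin{equation}\label{Trace}
(\partial_t-\tilde\Delta)\log\tr_\chi\omega\le C_{3.1}
\end{equation}
uniformly in time. So $\tr_\chi\omega\le Ce^{Ct}$, and the Evans-Krylov and Schauder estimates give existence for all time.

Fix $N>0$ and put $\xi_N=-\frac1N\sup\varphi_N$. We claim that $\xi_N\le\xi$. Let
\[v_t=\frac1N\int_t^{t+N}\varphi_\tau\,d\tau,\qquad q=-\dot v=\frac{\varphi_t-\varphi_{t+N}}N.\]
Then $0\le\varphi-v\le CN$. The comparison principle gives $\xi_N\le q\le C$, and convexity gives $Q_b(\theta+dd^cv)\le q$.

Both $1/Q$ and $\log\det$ are concave. So $Q_b$ is a sum of log-convex functions, hence log-convex. At points where $Q_b=Q_b(\omega)\le q$, it follows that
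\[(\partial_t-\tilde\Delta)(\varphi-v)\ge q-Q_b+Q_b\log\frac{Q_b}q\ge\frac{(q-Q_b)^2}{2C}.\]
For $\delta>0$, put $y=\xi_N-\delta-Q_b$ and $G=ty-\frac{2C}\delta(\varphi-v)$. At a positive maximum of $G$ on a finite time interval we would have $t>0$, $y>0$ and $q-Q_b\ge y+\delta$. This gives
\[0\le(\partial_t-\tilde\Delta)G\le y-(y+\delta)^2/\delta<0,\]
which is absurd. Thus $G\le0$. Letting $t\to\infty$ and then $\delta\to0$ proves the claim.

At $t=0$ we now have
\[Q_b(\theta+dd^cv_0)\le-\frac{\varphi_N}N\le\xi+\frac{\sup\varphi_N-\varphi_N}N.\]
The last term tends to $0$ in $L^1$ as $N\to\infty$. Take a weak limit and use Lemma \ref{Closure}.
\end{proof}

\begin{corollary}\label{Nef}
Let $Y^p$ be a compact connected K\"ahler manifold. Let $L$ be a nef class with $L^p>0$, and let $\chi$ be closed, semipositive, and positive on a Zariski open dense set. Then $L$ contains a closed positive current $S$ with $Q(S)\le p[\chi]\cdot L^{p-1}/L^p$.
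\end{corollary}
\begin{proof}
Apply Lemma \ref{Flow} with $b=0$ to $L+t[\kappa]$ and $\chi+t\kappa$, where $\kappa$ is K\"ahler. The minimum of $Q$ is at most its average, which is the slope. Let $t\downarrow0$.
\end{proof}

The next argument replaces concentration of mass by a duality in the spirit of Chiose and Popovici \cite{Chiose,Popovici}.

\begin{lemma}\label{Gain}
Let $\theta$ and $\chi$ be K\"ahler forms on $Y^n$ with $Q(\theta)\le s$. Then $[\theta]$ contains a closed positive current $S$ with
\[P(S)\le s-\epsilon,\qquad\epsilon=\frac{\int\chi^n}{4ns^{n-1}\int\theta^n}.\]
\end{lemma}
\begin{proof}
Put $a=\frac1{4n}s^{1-n}$ and $E=\int(s\theta^n-n\chi\wedge\theta^{n-1})\ge0$. Let $g>0$ be smooth with $\int g\chi^n=1$. Apply Theorem \ref{Chen} with $f=-a+(E+a\int\chi^n)g$, and call the solution $\omega$. Since $\sigma_i<s$ for $i<n$, we have $\sigma_n\ge a\prod_i\sigma_i$. Therefore
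\[s-P(\omega)=\sigma_n+f\prod_i\sigma_i\ge\Big(a\int\chi^n\Big)\,g\,\frac{\chi^n}{\omega^n}.\]
By the Cauchy-Schwarz inequality, $\int g^2(\chi^n/\omega^n)\chi^n\ge1/\int\theta^n$. Hence
\begin{equation}\label{Dual}
\int P(\omega)\,g\,\chi^n\le s-\epsilon,\qquad 0\le P(\omega)\le s.
\end{equation}

Let $\mathcal C\subset L^1(\chi^n)$ be the convex set of functions which dominate $P(\omega)$ for some K\"ahler $\omega\in[\theta]$. Suppose that the constant $s-\epsilon$ is not in its closure. The Hahn-Banach theorem gives a bounded $g\ge0$ with $\int g\chi^n=1$ and $\inf_{h\in\mathcal C}\int hg\chi^n>s-\epsilon$. Approximating $g$ in $L^1$ by smooth positive densities contradicts \eqref{Dual}. So $s-\epsilon$ lies in the closure, and Lemma \ref{Closure} gives $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Analysis}]
Write $T=\omega_u$, so that $Q(T)=\zeta$ almost everywhere. On a principalization write $\pi^*\omega_{u_m}=\theta+[D]$, and fix a K\"ahler form $\kappa$. Lemma \ref{Gain} applies to $\theta+t\kappa$ and $\pi^*\chi+t^2\kappa$ with $s=\zeta+C/m+nt$. Let $t\downarrow0$, add $[D]$ and push forward. Since $\int\theta^n\le\int\omega_0^n$, the gain is bounded below independently of $m$. For large $m$ we obtain a current in $[\omega_0]$ with $P\le\zeta-\epsilon$ for some $\epsilon>0$. Theorem \ref{Regularization} turns it into a strict subsolution.

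Now let $\psi\le0$ be any strict subsolution, with $P(\omega_\psi)\le\zeta-\epsilon$. Let $\omega_t=\omega_0+dd^c\varphi_t$ solve the J-flow. Lemmas \ref{Flow} and \ref{Models} give $\lim\min Q(\omega_t)\ge\zeta$. So $Q(\omega_t)\ge\zeta-\epsilon/4$ for $t\ge t_1$. Let $\tilde\varphi$ be $\varphi$ minus its $\chi^n$-average. Then $\tilde\varphi\le C$ and $\|\tilde\varphi\|_{L^1}\le C$.

We first show that $\tilde\varphi\ge\psi-C$ for $t\ge t_1$, by the method of \cite{Szekelyhidi}. Take a unit coordinate ball, from a uniform family, centered at a minimum point of $\tilde\varphi-\psi$. By \eqref{Perturb}, we can fix $\delta>0$ with $P(\omega_\psi-\delta dd^c|z|^2)\le\zeta-\epsilon/2$. Put $h=\tilde\varphi-\psi+\delta|z|^2$. Let $\Gamma$ be the set of minimum points of the functions $h-l$, where $l$ is real linear of norm at most $\delta/2$. These points are interior and are not poles of $\psi$.

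On $\Gamma$ we have $D^2h\ge0$, so $P(\omega_t)\le\zeta-\epsilon/2$. Thus $\sigma_n=Q-P\ge\epsilon/4$, that is, $\omega_t\le4\chi/\epsilon$. It follows that $0\le D^2h\le C$ on $\Gamma$, and the area formula gives $|\Gamma|\ge1/C$. Also $\tilde\varphi\le\min(\tilde\varphi-\psi)+\delta$ on $\Gamma$. The $L^1$ bound now gives $\min(\tilde\varphi-\psi)\ge-C$.

Next, let $\lambda_n$ be the largest eigenvalue of $\omega_t$, and let $B_i$ be the diagonal entries of $\omega_\psi$ in the same frame. We have $B_i/\lambda_i^2-2/\lambda_i\ge-1/B_i$ and $\sum_{i<n}1/B_i\le P(\omega_\psi)$. Hence
\[(\partial_t-\tilde\Delta)(\tilde\varphi-\psi)\ge\zeta-\frac\epsilon4+\sum_i\Big(\frac{B_i}{\lambda_i^2}-\frac2{\lambda_i}\Big)\ge\frac{3\epsilon}4-\frac2{\lambda_n}.\]
Put $A=4C_{3.1}/\epsilon$. The function $\log\tr_\chi\omega_t-A(\tilde\varphi-\psi)$ tends to $-\infty$ at the poles. By \eqref{Trace}, $\lambda_n\le4/\epsilon$ at any maximum with $t>t_1$. So the function is bounded above, and
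\[C^{-1}\chi\le\omega_t\le Ce^{-A\psi}\chi.\]

On compact sets away from the poles, $Q$ is therefore uniformly H\"older by the Krylov-Safonov estimate. The $C^{2,\alpha}$ estimate of \cite{TWWY} and the Schauder estimates then bound all derivatives of $\omega_t$. Since $\omega_t\to T$ as currents, the convergence is locally smooth.
\end{proof}

\section{Removal of poles and its application}

We need the following lemma, in which $\mass$ denotes the total non-pluripolar Monge-Amp\`ere mass.

\begin{lemma}[{\cite[Lemma 4.3]{DarvasDiNezzaLu}}]\label{DDL}
Let $\vartheta$ represent a big class on a compact connected K\"ahler manifold of dimension $p$. Let $u\le v$ be $\vartheta$-psh with $\mass(u)>0$. If $B>1$ and
\[\mass(v)-\mass(u)<B^{-p}\,\mass(v),\]
then there is a $\vartheta$-psh function $g\not\equiv-\infty$ with $g+(B-1)v\le Bu$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{Removal}]
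Write $R=P_k$ and assume $\psi\le0$. By Theorem \ref{Regularization}, it suffices to find an $\omega_0$-psh function which is not identically $-\infty$ on $V$ and satisfies $R\le s-\epsilon'$.

If $V$ is a point, take a small coordinate ball around it with a potential $\rho$ of $\omega_0$. On this ball replace $\psi$ by $\max(\psi,A|z|^2-\rho-C)$, with first $A$ and then $C$ large. From now on $p=\dim V\ge1$. Unnumbered constants in bounds for potentials may depend on $m$.

\medskip
\emph{(a) Choice of constants.}
Let $U_m$ be the regularized supremum of all $\omega_0$-psh functions $v\le0$ with $R(\omega_v)\le s+1/m$. These functions decrease in $m$, and $R(\omega_{U_m})\le s+1/m$ by Lemma \ref{Closure}. Let $u_m$ be the $m$-th regularization of $U_m$. Then
\[R(\omega_{u_m})\le s+C_{4.1}/m\]
with $C_{4.1}$ independent of $m$. By (H), $u_m$ is not identically $-\infty$ on $V$. Put $K=(C_{4.1}+1)/\epsilon_0$. For large $m$, convexity gives
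\[\psi_m:=\Big(1-\frac Km\Big)u_m+\frac Km\psi,\qquad R(\omega_{\psi_m})\le s-\frac1m.\]

Let $Z'$ be the union of the other components of the pole set of $\psi$. By the Nullstellensatz there is $a\ge2/K$ such that
\begin{equation}\label{Null}
\psi\ge a\log\big(|\cI_V|\,|\cI_{Z'}|\big)-C.
\end{equation}
By \eqref{Perturb}, we can fix $0<\eta<1$ such that on $V$ the inequality $R(A)\le s-\epsilon$ implies $R(A-2\eta\omega_0)\le s-\epsilon/2$. Put
\[B=Ka/\eta>1,\qquad\gamma=2Ka/m.\]

The masses $\mass(u_m)=\int_V\omega_{u_m}^p$, taken outside the poles, are bounded above. They are bounded below by a positive constant, since $\omega_{u_m}\ge\chi/(s+1)$ for large $m$. Let $\ell>0$ be their lower limit. Fix a large $m_0$ such that
\begin{equation}\label{Mass}
\mass(u_{m_0})-\ell<B^{-p}\,\mass(u_{m_0}).
\end{equation}

Choose a composition of blow-ups $\pi:Y\to M$ which is an isomorphism over the generic point of $V$, principalizes the ideal of $u_{m_0}$, and makes the strict transform $V'$ smooth. Write $\pi^*\omega_{u_{m_0}}=\theta+[D]$. Fix a K\"ahler form $\kappa$ on $Y$ and a quasi-psh function $\phi_E\le0$, with poles only on the exceptional locus, such that $\pi^*\omega_0+dd^c\phi_E\ge\kappa$. Let $d$ be the $\kappa$-distance to $V'$, let $\mathfrak j$ be the Jacobian ideal of $\pi$, and put
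\[\mathfrak a=(\cI_V\mathcal O_Y:\cI_{V'})\cdot\cI_{Z'}\mathcal O_Y.\]
Neither $\mathfrak a$ nor $\mathfrak j$ vanishes identically on $V'$. All these objects are now fixed, and $m$ will be a sufficiently large multiple of $m_0$.

\medskip
\emph{(b) A very singular subsolution on $V'$.}
We have $U_m\le U_{m_0}\le u_{m_0}+C$, so $\cI(mU_m)\subset\cI(mu_{m_0})$. The divisor $mD$ is integral. By the change of variables formula, and because an $L^2$ meromorphic function is holomorphic,
\[\mathfrak c=\cI(mU_m)\cdot\mathfrak j\cdot\mathcal O_Y(mD)\]
is an ideal of $\mathcal O_Y$. It satisfies
\begin{equation}\label{Residual}
\tfrac2m\log|\mathfrak c|=u_m-u_{m_0}+\tfrac2m\log|\mathfrak j|+O(1).
\end{equation}
The ideal $\mathfrak b=\mathfrak a\mathfrak c$ does not vanish identically on $V'$.

Put $\Psi=\psi_m-u_{m_0}$ on $Y$. By \eqref{Null}, \eqref{Residual} and $Ka\ge2$,
\[\Psi\ge\tfrac2m\log|\mathfrak c|+\tfrac{Ka}m\log(d\,|\mathfrak a|)-C\ge\tfrac\gamma2\log(d\,|\mathfrak b|)-C.\]
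Consequently there is a constant $C_{4.2}$, depending on $m$, such that
\begin{equation}\label{Lower}
\Psi\ge\gamma\log d-C_{4.2}\qquad\text{on }\{d\le|\mathfrak b|\}.
\end{equation}

Since $\mathfrak c$ is an ideal, $\cI(mU_m)$ vanishes along each component of $D$ at least to the order of $mD$ minus that of $\mathfrak j$. Hence, for a constant $C_{4.3}\ge0$ independent of $m$,
\[u_m\le v_m+C,\qquad v_m:=\Big(1-\frac{C_{4.3}}m\Big)u_{m_0}.\]
As $m\to\infty$,
\[\mass(v_m)=\int_{V'}\Big(\big(1-\tfrac{C_{4.3}}m\big)\theta+\tfrac{C_{4.3}}m\pi^*\omega_0\Big)^p\longrightarrow\mass(u_{m_0}).\]
By \eqref{Mass}, Lemma \ref{DDL} applies on $V'$ to $u_m-C$ and $v_m$ for large $m$. Since $u_{m_0}\le v_m\le0$, it gives a $\pi^*\omega_0$-psh function $g$ on $V'$ with $g\le B(u_m-u_{m_0})$. By \eqref{Residual},
\[\eta g\le\gamma\log|\mathfrak c|-\gamma\log|\mathfrak j|+C.\]

Take $w$ from (H) with $\delta=1/m_0$. Then $w\le u_{m_0}+C$, so $w-u_{m_0}$ extends to a $\theta$-psh function on $V'$. Define
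\[\hat w=w-u_{m_0}+\eta g+\eta\phi_E+\gamma\log\big(|\mathfrak j|\,|\mathfrak a|\big).\]
This function is quasi-psh on $V'$, and
\begin{equation}\label{Upper}
\hat w\le\gamma\log|\mathfrak b|+C.
\end{equation}
The last term of $\hat w$ has Hessian at least $-C\gamma\kappa$, with $C$ independent of $m$. So for large $m$,
\[(\theta+dd^c\hat w)_\ac\ge(\omega_w)_\ac-2\eta\,\pi^*\omega_0+\tfrac\eta2\kappa.\]
Let $\hat\chi=\pi^*\chi+\frac{\epsilon\eta}{8n}\kappa$, a K\"ahler form on $Y$. By the choice of $\eta$,
\begin{equation}\label{Strict}
R_{\hat\chi}(\theta+dd^c\hat w)\le s-\epsilon/4\qquad\text{on }V'.
\end{equation}

\medskip
\emph{(c) Local extensions.}
Choose finitely many charts $(z_i,\xi_i)\in\mathbb C^p\times\mathbb C^{n-p}$ of $Y$, independent of $m$, defined near $\{|z_i|\le4,|\xi_i|\le1\}$. We require that $V'=\{\xi_i=0\}$ in each chart and that the sets $\{|z_i|<1\}$ cover $V'$. Let $\rho_i$ be a potential of $\theta$. Then $\phi_i=\hat w+\rho_i(\cdot,0)$ is psh in $z_i$. Put
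\[\hat\phi_i(z,r)=\sup_{|y-z|\le r}\phi_i(y),\qquad W_i^0(z,\xi)=\hat\phi_i(z,|\xi|)+A|\xi|^2-\rho_i(z,\xi)\]
for $|z|\le3$.

The function $W_i^0+\rho_i$ is the supremum of $\phi_i(z+G\xi)+A|\xi|^2$ over linear maps $G$ of norm at most one. In the coordinates $(y,\xi)=(z+G\xi,\xi)$, each of these has the block diagonal Hessian $dd^c\phi_i(y)\oplus A\,dd^c|\xi|^2$. Given $\delta'>0$, for small $|\xi|$ we have, uniformly in $G$,
\[\hat\chi\le(1+\delta')\,\hat\chi|_{V'}(y)\oplus C_{\delta'}\,dd^c|\xi|^2.\]
So each Hessian has $R_{\hat\chi}\le(1+\delta')(s-\epsilon/4)+nC_{\delta'}/A$. Fix $\delta'$ small and then $A$ large. Lemma \ref{Closure} gives $R_{\hat\chi}(\theta+dd^cW_i^0)\le s-\epsilon/6$ near $V'$.

We now compare two charts, in the manner of \cite{BlockiKolodziej} and \cite[Section 4]{Chen}. Let $x$ be a point close to $V'$, but not on it, with $|z_i(x)|\le3$ and $|z_j(x)|\le2$. Put $z=z_j(x)$ and $r=|\xi_j(x)|$, so $r$ is comparable to $d=d(x)$. The ball used in $W_i^0(x)$ lies within distance $Cd$ of $x$. Hence, for some $\Lambda>1$ depending only on the charts,
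\[W_i^0(x)\le\hat\phi_j(z,\Lambda r)-\rho_j(x)+Cd.\]
Suppose that $W_i^0(x)\ge\gamma\log d-C_{4.2}$. Then $\hat\phi_j(z,\Lambda r)\ge\gamma\log r-C$. Since $\hat\phi_j$ is convex in $\log r$ and bounded above,
\[\hat\phi_j(z,\Lambda r)-\hat\phi_j(z,r)\le\log\Lambda\cdot\frac{\hat\phi_j(z,1)-\hat\phi_j(z,\Lambda r)}{-\log(\Lambda r)}\le2\gamma\log\Lambda\]
for small $r$. We conclude that there is $d_0>0$, depending on $m$, such that for $0<d<d_0$,
\begin{equation}\label{Compare}
W_i^0\ge\gamma\log d-C_{4.2}\quad\Longrightarrow\quad W_i^0<W_j^0+3\gamma\log\Lambda.
\end{equation}
We may also assume that every point with $d<d_0$ has $|z_j|<2$ for some $j$.

Fix a smooth function $-1\le\tau(z)\le0$ which vanishes for $|z|\le2$ and equals $-1$ near $|z|=3$. Put
\[W_i=W_i^0+3\gamma\log\Lambda\cdot\tau(z_i).\]
The correction is $O(1/m)$ in $C^2$. So, for large $m$, \eqref{Perturb} gives
\[R_{\pi^*\chi}(\theta+dd^cW_i)\le R_{\hat\chi}(\theta+dd^cW_i)\le s-1/m.\]
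We now fix $m$.

\medskip
\emph{(d) Gluing.}
Choose $0<\delta\le1$ with $\delta|\mathfrak b|<d_0$ on $Y$, and consider the cusp
\[O=\{0<d<\delta|\mathfrak b|\}.\]
By \eqref{Upper} and the Lipschitz continuity of $|\mathfrak b|$, we have $W_i\le\gamma\log(|\mathfrak b|+Cd)+C$. On the outer part $O\cap\{d>\delta|\mathfrak b|/2\}$ this is at most $\gamma\log d+C$. By \eqref{Lower}, there is $C_{4.4}\ge0$ such that $W_i-C_{4.4}<\Psi$ there for all $i$.

Let $Y^\circ$ be the complement of $V'$, $D$, the zeros of $\mathfrak b$, the exceptional locus and the poles of $\psi_m$. On $Y^\circ$ define
\[\tilde\Psi=\begin{cases}\max\big(\Psi,\ \max_{\{i:|z_i|<3\}}W_i-C_{4.4}\big)&\text{in }O,\\ \Psi&\text{outside }O.\end{cases}\]
Near $\partial O\cap Y^\circ$ we have $\tilde\Psi=\Psi$. At a point of $O$ near $\{|z_i|=3\}$, either $W_i-C_{4.4}<\Psi$, or \eqref{Lower} and \eqref{Compare} give $W_i<W_j$ for every $j$ with $|z_j|<2$.

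Thus $\tilde\Psi$ is locally a maximum of finitely many functions, each satisfying $R_{\pi^*\chi}(\theta+dd^c\,\cdot\,)\le s-1/m$. The function $\tilde\psi=\tilde\Psi+u_{m_0}$ is bounded above. So it extends to an $\omega_0$-psh function on $M$, and $R(\omega_{\tilde\psi})\le s-1/m$.

Finally, choose $y\in V'$ outside $D$ and the exceptional locus, with $\hat w(y)>-\infty$ and $|\mathfrak b|(y)>0$. Choose $j$ with $|z_j(y)|<1$. Near $y$ we have $\tilde\psi\ge W_j-C_{4.4}+u_{m_0}$ almost everywhere, hence everywhere, as both sides are quasi-psh. Since $W_j(y)=\hat w(y)$, the function $\tilde\psi$ is finite at $\pi(y)\in V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Theorem \ref{Analysis} gives (4)$\Rightarrow$(3). The implications (3)$\Rightarrow$(1)$\Rightarrow$(2) are clear.

(2)$\Rightarrow$(5). Write $T=\omega_u$. Near $x$, the function $u$ is bounded and $P(T)=\zeta-\sigma_n\le\zeta-1/C$. Choose a smooth function $0<f\le\zeta$ with $f(x)<\zeta$ and $P(T)\le f$. The regularization $u_m$ has no pole at $x$, and
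\[Q(\omega_{u_m})\le\zeta+C/m,\qquad P(\omega_{u_m})\le f+C/m.\]
Let $V\ni x$ have dimension $1\le p<n$. The trace of $\chi|_V$ with respect to $\omega_{u_m}|_V$ is at most $f+C/m$. Also $\omega_{u_m}\ge\chi/(\zeta+1)$ and $\int_V\omega_{u_m}^p\le\int_V\omega_0^p$. Therefore
\[\frac{p\int_V\chi\wedge\omega_{u_m}^{p-1}}{\int_V\omega_{u_m}^p}\le\zeta+\frac Cm-\frac{\int_V(\zeta-f)\chi^p}{(\zeta+1)^p\int_V\omega_0^p}.\]
The last fraction is positive and independent of $m$. By Lemma \ref{Models}, $\zeta_V<\zeta$.

(5)$\Rightarrow$(4). Let $Z$ be the intersection of the pole sets of all strict subsolutions. It is a proper analytic set by Theorem \ref{Analysis}, and it is already the intersection of finitely many of them. Regularizing their maximum, we obtain a strict subsolution $\psi$ whose pole set is exactly $Z$. Theorem \ref{Removal}, with $k=n-1$ and $s=\zeta$, shows that $Z$ has no isolated points.

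Suppose that (5) holds and that $x$ lies on a component $V$ of $Z$. Choose $\epsilon>0$ with $\zeta_V<\zeta-\epsilon$. For each $\delta>0$ there is a model $(\pi,D,L)$ adapted to $V$, of level at most $\zeta+\delta/2$, with $\mu_{V'}(L)\le\zeta-\epsilon$.

Adding to $\pi^*\chi$ the multiple $t$ of a K\"ahler form in $L$ raises each slope by at most $nt$. So Theorem \ref{Chen}, with $f$ constant, gives a K\"ahler form $\theta\in L$ with $P_{\pi^*\chi}(\theta)\le\zeta+\delta$. Define $v$ by $\pi^*\omega_v=\theta+[D]$.

On a resolution of $V'$, Corollary \ref{Nef} gives $w'\le0$ with $Q(\theta+dd^cw')\le\zeta-\epsilon$. Since $\dim V\le n-1$, we have $P_{n-1}=Q$ on $V$. Hence $v$ and $w=v+w'$ verify (H). Theorem \ref{Removal} now gives a strict subsolution whose poles do not contain $V$, which contradicts $V\subset Z$.

Thus the conditions fail exactly on $Z$. By (5), this set depends only on the two classes.
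\end{proof}

\section{The energy of the J-flow}

In this section we prove Theorem \ref{Energy}. For a K\"ahler form $\omega\in[\omega_0]$, put
\[e_\omega(s)=\int_M(s-Q(\omega))_+\,\omega^n.\]
The function $F$ is nondecreasing and Lipschitz, because $0<L^n\le[\omega_0]^n$ for every model. For $s\le0$ both $e_\omega$ and $F$ vanish, so the lemmas below only concern $s>0$.

\begin{lemma}\label{EnergyLower}
We have $e_\omega\ge F$.
\end{lemma}
\begin{proof}
Take a model and a K\"ahler form $\theta\in L$. Outside $D$ we can write $\pi^*\omega=\theta+dd^cg$, where $g$ is smooth and tends to $+\infty$ along $D$. Let $v$ be the largest $\theta$-psh function below $g$. It is bounded above, so we may truncate $g$ smoothly near $D$ without changing $v$ or the contact set $\{v=g\}$.

By \cite{Tosatti1}, $v$ is $C^{1,1}$. The form $\theta_v=\theta+dd^cv$ equals $\pi^*\omega$ almost everywhere on the contact set, and $\theta_v^n=0$ off it. Therefore
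\[sL^n-n\pi^*[\chi]\cdot L^{n-1}=\int_Y\big(s\theta_v^n-n\pi^*\chi\wedge\theta_v^{n-1}\big)\le e_\omega(s).\qedhere\]
\end{proof}

\begin{lemma}\label{Defect}
If a closed positive current $S\in[\omega_0]$ satisfies $Q(S)\le s$, then
\[\int_M(s-Q(S_\ac))\,S_\ac^n\le F(s).\]
\end{lemma}
\begin{proof}
Write $S=\omega_u$ and $s'=s+C/m$. On a principalization, write $\pi^*\omega_{u_m}=\theta+[D]$. The function $g=\max(u-u_m,-j)$ is bounded and $\theta$-psh. By Lemma \ref{Closure}, the current $S'=\theta+dd^cg$ has $Q(S')\le s'$. The Bedford-Taylor measure
\[\beta=s'(S')^n-n\pi^*\chi\wedge(S')^{n-1}\]
does not charge analytic sets. Its total mass is cohomological, and is at most $F(s')$ by Lemma \ref{Models}.

We claim that $\beta\ge(s'-Q(S'_\ac))(S'_\ac)^n$. On a small ball outside $D$ and the exceptional locus, replace $\pi^*\chi$ by a constant form $\chi_0\le\pi^*\chi$ and smooth the potential by convolution. The corresponding measures are nonnegative and converge weakly. Their densities converge almost everywhere. Fatou's lemma gives the inequality for $\chi_0$, and shrinking the balls proves the claim.

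Almost everywhere on $\{u>u_m-j\}$ we have $S'_\ac=S_\ac$. Let $j\to\infty$ and then $m\to\infty$.
\end{proof}

\begin{lemma}\label{EnergyUpper}
For every $s$, we have $\inf_\omega e_\omega(s)=F(s)$.
\end{lemma}
\begin{proof}
Choose $b$ with $b\int\chi^n>F(s)$, and take $\xi$ and $S$ from Lemma \ref{Flow}. Then $b\chi^n\le(\xi-Q(S_\ac))S_\ac^n$. By Lemma \ref{Defect},
\[F(\xi)\ge b\int\chi^n>F(s),\]
so $\xi>s$. At a large time, the flow in Lemma \ref{Flow} therefore gives a K\"ahler form $\omega$ with $Q_b(\omega)\ge s$. This says that $(s-Q(\omega))\omega^n\le b\chi^n$. Hence $e_\omega(s)\le b\int\chi^n$, and we let $b\int\chi^n\downarrow F(s)$. The reverse inequality is Lemma \ref{EnergyLower}.
\end{proof}

The last lemma uses X.~X.~Chen's observation \cite{XChen2} that the J-flow shortens paths of potentials.

\begin{lemma}\label{Independent}
Let $\Phi$ be convex. Along every J-flow, $\mathcal E(\omega)=\int_M\Phi(Q(\omega))\,\omega^n$ decreases to $\inf\mathcal E$.
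\end{lemma}
\begin{proof}
Since $Q$ stays bounded along each flow, we may assume by uniform approximation that $\Phi$ is smooth. Put
\[\Omega=n\big(Q\omega^{n-1}-(n-1)\chi\wedge\omega^{n-2}\big),\]
so that $dd^ch\wedge\Omega=(\tilde\Delta h)\,\omega^n$ and $\Omega>0$. The variation of $\mathcal E$ in the direction $h$ is
\begin{align*}
&\int dd^ch\wedge\big(n(n-1)\Phi'\,\chi\wedge\omega^{n-2}+n(\Phi-Q\Phi')\,\omega^{n-1}\big)\\
&\qquad=\int\Phi''(Q)\,dQ\wedge d^ch\wedge\Omega.
\end{align*}
Taking $h=-Q$, we see that $\mathcal E$ decreases along the flow and that
\[\int_0^\infty\!\!\int\Phi''(Q)\,dQ\wedge d^cQ\wedge\Omega\,dt\le C.\]

Join two initial potentials by a segment, and let $\varphi^\tau_t$, $0\le\tau\le1$, be the resulting flows. Then $h=\partial_\tau\varphi$ satisfies $\dot h=\tilde\Delta h$. Using $dd^c\Omega=n\,dd^cQ\wedge\omega^{n-1}$, we get
\[\frac d{dt}\int h^2\omega^n=-2\int dh\wedge d^ch\wedge\Omega.\]
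So $\int_0^\infty\int dh\wedge d^ch\wedge\Omega\,dt\le C$. Both bounds are uniform in $\tau$, and the Cauchy-Schwarz inequality gives $\int_0^\infty|\partial_\tau\mathcal E|\,dt\le C$.

The difference of the energies of the two flows is therefore integrable in $t$. Their limits must agree. The common limit is at most the energy of any initial metric, so it equals $\inf\mathcal E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Energy}]
Let $\nu_t$ be the push-forward of $\omega_t^n$ by $Q(\omega_t)$. These measures are supported in a fixed compact interval, with mass $[\omega_0]^n$ and barycenter $c_0$. Moreover $e_{\omega_t}''=\nu_t$. Lemmas \ref{EnergyUpper} and \ref{Independent} give $e_{\omega_t}(s)\downarrow F(s)$ for every $s$. Hence $\nu_t\to\nu$.

This gives the support, mass and barycenter of $\nu$, and, with Lemma \ref{Independent}, the formula for the infimum. Finally, $F(s)=0$ exactly when $s\le\zeta$. So $\zeta$ is the minimum of the support.
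\end{proof}

\section{Restricted volumes}

In this section we prove Theorem \ref{Restricted}. Choose the K\"ahler forms so that $\alpha=[\omega_0]-[\chi]$. The inequality $P_1(\omega_v)\le s$ means $\omega_v\ge\chi/s$. Thus $\omega_v-\chi$ is a K\"ahler current in $\alpha$ exactly when $P_1(\omega_v)\le1-\epsilon_0$ for some $\epsilon_0>0$.

The non-K\"ahler locus $Z$ is the intersection of the pole sets of such functions with analytic singularities. As in Section 4, it is the pole set of one of them. If $V\not\subset Z$, this function shows that $\mathrm{vol}_{M|V}(\alpha)>0$. By Theorem \ref{Removal} with $k=s=1$, the set $Z$ has no isolated points. It remains to show that each component $V$ of $Z$ has restricted volume zero.

Suppose instead that $\mathrm{vol}_{M|V}(\alpha)>e>0$, and put $p=\dim V$. For every small $\delta>0$ there is $v$ with analytic singularities, not identically $-\infty$ on $V$, such that
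\[\omega_v\ge(1-\delta)\chi,\qquad\int_V\big(\omega_v-(1-\delta)\chi\big)^p\ge e.\]
On a principalization, write $\pi^*(\omega_v-(1-\delta)\chi)=\theta+[D]$. Let $L$ be the nef class defined by $\theta$ on a resolution of the strict transform of $V$. Then $L^p\ge e$. The difference $[\omega_0]-L$ is pseudoeffective there, so
\[[\chi]\cdot L^{p-1}\le C_{6.1}:=\int_V\chi\wedge\omega_0^{p-1}.\]

Corollary \ref{Nef} gives $w'\le0$ with $\theta+dd^cw'\ge\epsilon_1\chi$, where $\epsilon_1=e/(pC_{6.1})$ does not depend on $\delta$. This is also a consequence of Popovici's theorem \cite{Popovici}. For $w=v+w'$ and $\delta\le\epsilon_1/2$, we obtain
\[P_1(\omega_v)\le\frac1{1-\delta}\quad\text{on }M,\qquad P_1(\omega_w)\le\frac1{1+\epsilon_1/2}\quad\text{on }V.\]
So (H) holds. Theorem \ref{Removal} gives a K\"ahler current in $\alpha$ with analytic singularities which do not contain $V$. This contradicts $V\subset Z$ and proves Theorem \ref{Restricted}.

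\end{document}
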